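# Uniform tightness of the maximum of the planar Gaussian free field: arbitrary domains and all supercritical percolation clusters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the maximum of the discrete Gaussian free field on any finite subset of $\mathbb Z^2$, with any killing, has exponential tails about its mean, with universal constants. We prove the same bounds, almost surely and with a deterministic centring, on the infinite percolation cluster for every $p>1/2$. This includes values of $p$ for which we show that the usual log-correlated centring is false. The proofs rest on a resampling inequality for branching Gaussian fields that does not require computing the expected maximum.

## 1. Introduction

Let $D\subset\mathbb Z^2$ be finite and nonempty. Given nearest-neighbour conductances $\omega\ge0$ and killing rates $\kappa\ge0$, put
$$\mathcal E(f)=\sum_{\{x,y\}}\omega_{xy}(f(x)-f(y))^2+\sum_{x\in D}\kappa(x)f(x)^2,\qquad f=0\text{ off }D.$$
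When $\mathcal E$ is positive definite, the Gaussian free field (GFF) $h$ on $D$ has density proportional to $e^{-\mathcal E/2}$. Write $G$ for its covariance and $M=\max_D h$. We study the bounds
$$P(M\ge EM+s)\le Ce^{-cs},\qquad P(M\le EM-s)\le Ce^{-cs^2}\qquad(s\ge0).\tag{1}$$

### Previous results

Take first $\omega\equiv1$, $\kappa\equiv0$, and $D$ a square of side $N$. Bolthausen, Deuschel and Giacomin [4] proved that $EM\sim\sqrt{2/\pi}\log N$. Bolthausen, Deuschel and Zeitouni [5] proved that $M-EM$ is tight along a subsequence. Bramson and Zeitouni [8] proved tightness along the full sequence by computing $EM$ up to $O(1)$. Ding [12] proved tail bounds, and Bramson, Ding and Zeitouni [7] proved convergence in law.

Biskup and Louidor [3] extended the convergence to scalings of a fixed domain with finitely many boundary components, each of positive diameter. Ding, Roy and Zeitouni [13] proved tightness for fields whose covariance in the bulk is logarithmic up to $O(1)$. These results give no bound that is uniform over domains. For example, they do not cover general perforated or very elongated sets.

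For i.i.d. conductances in $\{0\}\cup[\lambda,1]$, Schweiger and Zeitouni [19, Theorem 1.9] proved that
$$M-\sqrt{2/(\pi\bar a)}\,\big(\log N-\tfrac38\log\log N\big)\tag{2}$$
converges in law, provided that $p=\mathbf P(\omega_e>0)$ is close enough to $1$. Here $\bar a$ is the homogenized conductivity. They ask what happens for other $p>1/2$, and in particular whether their theorem extends to all $p>1/2$ for unit conductances [19, Question 1.10]. For general $p>1/2$ the expected maximum has order $\log N$ (Abe [1]), but to our knowledge tightness was open.

### New results

**Theorem 1.** There are universal constants $c,C>0$ such that (1) holds for $\omega\equiv1$, every finite nonempty $D\subset\mathbb Z^2$, and every $\kappa:D\to[0,\infty)$. In particular,
$$\sup_{D,\kappa}\operatorname{Var}M<\infty .$$

Both powers of $s$ in (1) are optimal. For the upper tail this is shown by squares [12], and for the lower tail by a single point.

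**Theorem 2.** Let the conductances be i.i.d. under $\mathbf P$, with values in $\{0\}\cup[\lambda,1]$, where $\lambda>0$ and $p>1/2$. Let $\mathcal C$ be the infinite cluster. Let $M_N$ be the maximum of the GFF on $\mathcal C\cap[0,N)^2$, with $\kappa\equiv0$.

There are deterministic $c,C>0$ and a deterministic sequence $(a_N)$ such that, $\mathbf P$-almost surely, for all large $N$, the maximum $M_N$ satisfies (1) and $|EM_N-a_N|\le C$.

Here $P$ and $E$ refer to the field in a fixed environment. We do not identify $a_N$ or prove convergence in law. We do show that $a_N$ is not always the centring in (2).

**Proposition 3.** For unit conductances and $p=0.99$,
$$\liminf_{N\to\infty} a_N/\log N>\sqrt{2/(\pi\bar a)}.$$

Thus [19, Theorem 1.9] does not extend to all $p>1/2$, although tightness does.

### Method

The main tool is Theorem 4 below. It uses the branching decomposition of [5] and the independent-copy idea of Dekking and Host [11], but takes a separate copy at every node of the tree.

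The principle that a delocalized maximum has small fluctuations goes back to Talagrand's $L^1$–$L^2$ inequality and to Chatterjee [9]. We also use two familiar devices: randomly shifted grids, as in metric embedding, and absorbing bounded covariance errors by a change of scale, as in [8, 13].

## 2. Notation and standard tools

We write $|\cdot|$ for the sup norm and $M_A=\max_{A\cap D}h$, with $\max\emptyset=-\infty$. A square of side $\rho$ has $\rho^2$ vertices, and $aQ$ is the concentric square $a$ times as large as $Q$. The letters $\zeta,\zeta_j$ denote standard normal variables, independent of everything else, and $\Psi(a)=P(\zeta>a)$.

**Markov property.** Let $h^A$ be the GFF on $D\cap A$. Then $h=h^A+\varphi$, where $\varphi$ is independent of $h^A$ and is $\mathcal E$-harmonic in $D\cap A$. The restrictions of $h^A$ to different connected components of $A$ are independent. If $X$ is the associated killed walk and $\tau_A$ its exit time from $A$, then
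$$\operatorname{Cov}(\varphi_x,\varphi_y)=E_xG(X_{\tau_A},y),\qquad \operatorname{Var}\varphi_x\le\max_{y\notin A}G(x,y).\tag{3}$$
Here $G$ vanishes off $D$, and killed paths contribute zero.

**Comparison.** Suppose that centred Gaussian vectors satisfy $EX_i^2\le EY_i^2$ and $E(X_i-X_j)^2\le E(Y_i-Y_j)^2$ for all $i,j$. Then
$$E(\max X-t)_+\le E(\max Y-t)_+\qquad(t\in\mathbb R).\tag{4}$$
This is the Sudakov–Fernique inequality [2, Theorem 2.2.3], after adjoining a coordinate equal to $t$.

**Overshoot.** Let $W$ be a $\sigma$-Lipschitz function of a standard Gaussian vector, with $P(W>0)=\Psi(a)$ and $a>0$. Gaussian isoperimetry gives $P(W>\sigma u)\le\Psi(a+u)\le e^{-au}\Psi(a)$ for $u\ge0$. Hence
$$EW_+\le(\sigma/a)\,P(W>0).\tag{5}$$

We also use the Borell–TIS, Dudley and Sudakov inequalities, and the following two results.

- **Ehrhard [14].** The function $t\mapsto\Psi^{-1}(P(M>t))$ is concave.
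- **Maurey–Pisier [18].** If $W$ is a $\sigma$-Lipschitz function of a standard Gaussian vector, then $EF(W-EW)\le EF(\frac\pi2\sigma\zeta)$ for every convex $F$.

## 3. An inequality for branching Gaussian fields

Consider a finite rooted tree in which each node $Q$ carries a nonempty subset of a finite set $S$. The subset is also denoted $Q$. The root carries $S$. The children of $Q$ carry disjoint subsets of $Q$, which need not cover $Q$. Write $A\prec Q$ if $A$ is a strict ancestor of $Q$.

Let $\xi_Q\in\mathbb R^S$ be independent Gaussian vectors, with $\xi_Q$ vanishing off $Q$. Put
$$h=\sum_Q\xi_Q,\qquad \phi_Q=\sum_{A\preceq Q}\xi_A,\qquad v_Q=\max_{x\in Q}\operatorname{Var}\phi_Q(x).$$
Let $M_A=\max_Ah$ and $M=M_S$.

**Theorem 4.** Let $t\in\mathbb R$, $L>0$ and $p_Q=P(M_Q>t)$. Suppose that $P(M>t)\le2^{-8}$, and that
$$0<p_Q\le e^{-v_Q/L^2}\quad\text{for every node }Q.$$
Then $E(M-t)_+\le CL\,P(M>t)$, with $C$ universal.

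**Proof.** *Step 0: contraction.* The index $j_Q=\lfloor\log_2(1/p_Q)\rfloor\ge8$ is nondecreasing along rays. Contract every edge whose endpoints have the same index. Give each contracted cluster the set of its top node and the sum of its fields.

This is a representation of the same $h$, of the same form, in which $j_Q$ strictly increases along rays. In the new tree,
$$\max_{x\in S}\operatorname{Var}\phi_Q(x)\le L^2(j_Q+1).\tag{6}$$
Indeed, the original nodes contributing to $\phi_Q(x)$ contain $x$ and have index at most $j_Q$. If $A$ is the deepest of them, the variance is at most the original $v_A\le L^2\log(1/p_A)$. We work in the new tree from now on.

Let $\eta_Q=\sum_{A\succ Q}\xi_A$, so that $h=\phi_Q+\eta_Q$ on $Q$. For each $Q$ let $\eta'_Q$ be a copy of $\eta_Q$. Take these copies independent of each other and of all the $\xi$'s. Define
$$T_Q=\max_Q(\phi_Q+\eta_Q'),\qquad B_Q=\max\Big(t,\ M_{S\setminus Q},\ \max_{A\prec Q}T_A\Big),$$
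$$Z_Q=\big(\min(M_Q,T_Q)-B_Q\big)_+ .$$
Let $\mathcal G_Q$ be generated by the $\xi_A$ with $A\not\succ Q$ and the $\eta'_A$ with $A\prec Q$. Then $B_Q$ is $\mathcal G_Q$-measurable. Given $\mathcal G_Q$, the fields $\phi_Q+\eta_Q$ and $\phi_Q+\eta'_Q$ are i.i.d.

*Step 1:*
$$E(M-t)_+\le2\sum_QEZ_Q.\tag{7}$$

Fix $s\ge t$ and put $\alpha_Q=P(B_Q\le s<M_Q)$. For a given $Q$ let
$$q=P(M_Q>s\mid\mathcal G_Q),\qquad q_1=\sum_{Q'}P(M_{Q\setminus Q'}\le s<M_{Q'}\mid\mathcal G_Q),$$
where $Q'$ runs over the children of $Q$.

We claim that $q_1\ge q-q^2$. The values of $h$ at points of $Q$ that lie in no child are $\mathcal G_Q$-measurable. If one of them exceeds $s$, then $q=1$ and the claim is trivial. Otherwise $q-q_1$ is the conditional probability that at least two of the conditionally independent events $\{M_{Q'}>s\}$ occur. Decomposing according to the first that occurs bounds this by $q^2$.

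Since $B_{Q'}=\max(B_Q,T_Q,M_{Q\setminus Q'})$, we obtain
$$\sum_{Q'}\alpha_{Q'}=E[\mathbf 1_{B_Q\le s}\,q_1(1-q)]\ge E[\mathbf 1_{B_Q\le s}(q-2q^2)].$$
Equivalently,
$$\alpha_Q-\sum_{Q'}\alpha_{Q'}\le2P\big(B_Q\le s<\min(M_Q,T_Q)\big).$$
Summed over $Q$, the left side telescopes to $P(M>s)$. Integrating over $s\ge t$ gives (7).

*Step 2:*
$$\sum_QP(Z_Q>0)\le2P(M>t).\tag{8}$$

Let $F_Q=\{T_Q\ge M_Q>B_Q\}\subset\{M>t\}$. Conditional exchangeability gives $P(Z_Q>0)\le2P(F_Q)$. It remains to see that the events $F_Q$ are disjoint.

If $A$ and $Q$ are incomparable, then $F_A\cap F_Q$ would give both $M_A>M_Q$ and $M_Q>M_A$. If $A\prec Q$, it would give $M_Q>T_A\ge M_A\ge M_Q$. This proves (8).

*Step 3:*
$$EZ_Q\le CL\,P(Z_Q>0)+2^{-j_Q/2}E\big[(M-t)_+;\,M_Q>M_{S\setminus Q}\big].\tag{9}$$

Put $\varepsilon=2^{-j_Q/2}$. Let $\mathcal H$ be generated by all the $\eta'_A$ and by the $\xi_A$ with $A\not\preceq Q$. The event
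$$H=\{P(T_Q>t\mid\mathcal H)>\varepsilon\}$$
depends only on $\eta'_Q$, so it is independent of $h$. By Markov's inequality, $P(H)\le p_Q/\varepsilon\le\varepsilon$. Also $Z_Q\le(M-t)_+\mathbf 1\{M_Q>M_{S\setminus Q}\}$. Thus $E[Z_Q;H]$ is at most the last term of (9).

Now condition on $\mathcal H$, and write $(\xi_A)_{A\preceq Q}$ as an affine image of a standard Gaussian vector. By (6), $W=\min(M_Q,T_Q)-B_Q$ is a $2L\sqrt{j_Q+1}$-Lipschitz function of that vector.

On $H^c$ we have $P(W>0\mid\mathcal H)\le\varepsilon$, because $W>0$ implies $T_Q>t$. Since $\Psi^{-1}(\varepsilon)\ge c\sqrt{j_Q}$, inequality (5) gives
$$E[Z_Q\mid\mathcal H]\le CL\,P(Z_Q>0\mid\mathcal H)\quad\text{on }H^c.$$
This proves (9).

*Conclusion.* The nodes with $M_Q>M_{S\setminus Q}$ form a chain, so their indices are distinct. Moreover $\sum_{j\ge8}2^{-j/2}<1/4$. Summing (9) and using (7) and (8) gives
$$E(M-t)_+\le4CL\,P(M>t)+\tfrac12E(M-t)_+ .\qquad\blacksquare$$

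## 4. A criterion for planar free fields

Let $h$ be any GFF as in Section 1. Define $t_*$ by
$$E(M-t_*)_+=1 .$$

**Proposition 5.** Suppose that there are $\Lambda\ge1$ and $r:D\to[1,\infty)$ such that:

- **(H1)** $G(x,y)\le\Lambda\big(1+\log_+\frac{r(x)}{1+|x-y|}\big)$ for all $x,y\in D$;
- **(H2)** $P(M_Q>t_*)\le\Lambda(\rho/r(x))^{1/\Lambda}$ for every square $Q$, of any side $\rho$, and every $x\in Q\cap D$.

Then (1) holds and $|EM-t_*|\le C$, with constants depending only on $\Lambda$.

**Proof.** We first show that, for some $C_1=C_1(\Lambda)\ge 2^8$,
$$E(M-t)_+\le C_1P(M>t)\qquad(t\ge t_*).\tag{10}$$
The left side is at most $1$, so we may assume that $P(M>t)\le2^{-8}$.

*Choosing a grid.* Fix $n\ge1$ with $2^n\ge\max r$, and let $z$ be uniform in $\{0,\dots,2^n-1\}^2$. For $0\le k\le n$ put
$$\Gamma_k=\{y\in\mathbb Z^2:\ y_1\equiv z_1\text{ or }y_2\equiv z_2\pmod{2^k}\}.$$
Let $U$ be the set of $x\in D$ such that
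$$1+\operatorname{dist}(x,\Gamma_k)\ge\frac{2^k}{32}\min\Big(\frac{2^k}{r(x)},\frac{r(x)}{2^k}\Big)\quad\text{for all }0\le k\le n.\tag{11}$$

For $u>0$, the probability that $1+\operatorname{dist}(x,\Gamma_k)<u$ is at most $4u2^{-k}$. The minima in (11) sum over $k$ to at most $4$. So each $x\in D$ lies in $U$ with probability at least $1/2$. Applying this to the maximizer of $h$, we can fix a deterministic $z$ for which
$$E(M_U-t)_+\ge\tfrac12E(M-t)_+.\tag{12}$$

*The tree.* For $1\le k\le n$, call the components of $\mathbb Z^2\setminus\Gamma_k$ the $k$-squares. They have side $2^k-1$. Take $D$ as the root and the $n$-squares as its children. The children of a $k$-square are the $(k-1)$-squares inside it.

Since $\Gamma_0=\mathbb Z^2$, iterating the Markov property gives $h=\sum_Q\xi_Q$ as in Section 3. For a $k$-square $Q$ we have $\phi_Q=h-h^{D\setminus\Gamma_{k-1}}$ on $Q$. For the root the same holds with $\Gamma_n$. Intersect all nodes with $U$ and discard the empty ones.

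By (3), (H1) and (11), the root has $v\le C$, and a square $Q$ of side $\rho$ has
$$v_Q\le C\big(1+\log_+(r_Q/\rho)\big),\qquad r_Q=\max_{Q\cap U}r .$$
By (H2) and our assumption on $t$,
$$\log\frac1{P(M_{Q\cap U}>t)}\ge\max\Big(8\log2,\ \frac1\Lambda\log\frac{r_Q}\rho-\log\Lambda\Big)\ge c\,v_Q .$$
Theorem 4 therefore applies to $h|_U$ with $L=L(\Lambda)$. Together with (12), it gives (10).

*Upper tail.* The function $u(t)=E(M-t)_+$ satisfies $u\le-C_1u'$ on $[t_*,\infty)$. Hence
$$P(M>t_*+s+1)\le u(t_*+s)\le e^{-s/C_1}\qquad(s\ge0).$$

*Lower tail.* By (10), $P(M>t_*)\ge1/C_1$. By Markov's inequality, $P(M>t_*+2C_1)\le1/(2C_1)$. So the concave function $b(t)=\Psi^{-1}(P(M>t))$ satisfies
$$b(t_*)\le C,\qquad b(t_*+2C_1)-b(t_*)\ge c.$$
It follows that $b(t_*-s)\le C-cs$, that is, $P(M\le t_*-s)\le\Psi(cs-C)$.

The two tail bounds give $|EM-t_*|\le C$, and then (1). ∎

To verify (H2), we show that if one small square had a good chance of exceeding $t_*$, then its many copies would force $E(M-t_*)_+>1$. We use the following lemma.

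**Lemma 6.** Let $W_1,\dots,W_m$ be independent, with values in $[-\infty,\infty)$, and let $\theta>0$. If $E(\max_j(W_j+\theta\zeta_j)-t)_+\le1$, then
$$\sum_jE(W_j-t+u)_+\le Ce^{(u+2)^2/\theta^2}\qquad(u\ge0).$$
In particular, suppose that $\theta^2=gk/4$ with $g>0$ and $k\ge1$, that $0<\delta\le\sqrt g/4$, and that $u\le\delta k+1$. Then the sum is at most $C(g)e^{k/2}$.

**Proof.** Put $X_j=W_j+\theta\zeta_j-t-2$. By Markov's inequality, $P(\max_jX_j\le0)\ge1/2$. Hence
$$1\ge\sum_jE[(X_j)_+;\ X_i\le0\text{ for all }i\ne j]\ge\tfrac12\sum_jE(X_j)_+ .$$
Also $E(X_j)_+\ge\Psi\big((u+2)/\theta\big)E(W_j-t+u)_+$. Finally, $\Psi(a)\ge ce^{-a^2}$ for $a\ge0$. ∎

## 5. Proof of Theorem 1

In this section $\omega\equiv1$, $g=1/(2\pi)$, and all constants are universal.

Let $p_\tau$ be the heat kernel of the walk on $\mathbb Z^2$ that jumps across each edge at rate $1$. Let $G^0_Q$ be its Green function in a square $Q$ of side $\rho$. We use these standard estimates [17], where $R\ge1$:
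$$p_\tau\le\frac C\tau,\qquad\int_0^{R^2}p_\tau(x,y)\,d\tau=g\log_+\frac R{1+|x-y|}+O(1),\tag{13}$$
$$G^0_Q(x,y)\le g\log_+\frac\rho{1+|x-y|}+C.\tag{14}$$
In the middle third of $Q$, (14) is an equality up to $O(1)$. By comparison with effective resistance in $\mathbb Z^2$, any GFF $\psi$ with unit conductances satisfies
$$E(\psi_x-\psi_y)^2\le2g\log|x-y|+C\qquad(x\ne y).\tag{15}$$

Let $H$ be the operator of $\mathcal E$ on $\ell^2(D)$, and let $q_\tau=e^{-\tau H}$, extended by zero off $D$. Then $0\le q_\tau\le p_\tau$ and $G=\int_0^\infty q_\tau\,d\tau$. Let $s_\tau(x)=\sum_yq_\tau(x,y)$ be the survival probability.

Call $R\ge1$ *unscreened* if $s_{R^2}(y)\ge1/2$ for some $y$. If $R$ is unscreened, so is every number in $[1,R]$.

### 5.1. Verification of (H1)

**Lemma 7.** There is $r:D\to\mathbb N$ such that (H1) holds with a universal constant, and $r(x)/2$ is unscreened whenever $r(x)\ge2$.

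**Proof.** For an integer $R\ge1$ let $\gamma_x(R)=\max_{|y-x|\ge R}G(y,x)$ and $B=\{w:|w-x|<R\}$. Stopping the walk on leaving $B$ gives
$$G(w,x)\le G_B^0(w,x)+\gamma_x(R)\quad\text{for all }w.\tag{16}$$
Let $y$ attain $\gamma_x(R)$. Using (13), (16) and $\sum_wG^0_B(w,x)\le CR^2$, we get
$$\gamma_x(R)=\int_0^{R^2}q_\tau(y,x)\,d\tau+\sum_wq_{R^2}(y,w)G(w,x)\le C_0+s_{R^2}(y)\gamma_x(R).$$
So $R$ is unscreened whenever $\gamma_x(R)>2C_0$.

Let $r(x)$ be the least $R$ with $\gamma_x(R)\le2C_0$. Then (14) and (16) give (H1). If $r(x)\ge2$, then $r(x)-1$ is unscreened, and $r(x)-1\ge r(x)/2$. ∎

### 5.2. A large set on which the field is almost free

**Lemma 8.** If $R$ is unscreened, there is $S\subset D$ with $|S|\ge cR^2$ such that, for all $a\in S$ and $b\in S\setminus\{a\}$,
$$Eh_a^2\ge g\log R-C,\qquad E(h_a-h_b)^2\ge2g\log|a-b|-C .$$

**Proof.** Put $T=R^2$, choose $y$ with $s_T(y)\ge1/2$, and let $u=Tq_T(y,\cdot)$. Then $0\le u\le C$ and $\sum u\ge T/2$.

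By Chebyshev's inequality for the free walk, the sum of $u$ over $\{|a-y|>C'R\}$ is at most $T/4$ if $C'$ is large. So for a small $c'>0$, the set
$$S_0=\{a:\ |a-y|\le C'R,\ u(a)\ge c'\}$$
has at least $cT$ points.

The spectral theorem gives $\|He^{-TH}\|\le1/T$. Therefore
$$\mathcal E(u)\le T\|q_{T/2}(y,\cdot)\|_2^2=Tq_T(y,y)\le C .$$
By symmetry of $q_\tau$ and the inequality $2u(a)u(b)\le u(a)^2+u(b)^2$,
$$\sum_au(a)^2(1-s_\tau(a))\le\langle u,(1-e^{-\tau H})u\rangle\le\tau\mathcal E(u)\le C\tau .$$
On the other hand,
$$(p_{2\tau}-q_{2\tau})(a,a)=\sum_b\big(p_\tau(a,b)^2-q_\tau(a,b)^2\big)\le\frac C\tau(1-s_\tau(a)).$$
Together these give $\sum_{a\in S_0}(p_\tau-q_\tau)(a,a)\le C$ for every $\tau>0$.

Integrate over $\tau\le T$ and use Markov's inequality. We obtain a set $S$, containing at least half of $S_0$, on which
$$\int_0^Tq_\tau(a,a)\,d\tau\ge\int_0^Tp_\tau(a,a)\,d\tau-C\ge g\log R-C .$$
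This gives the variance bound. Since $q_\tau$ is positive semidefinite and $q_\tau\le p_\tau$, for distinct $a,b\in S$ we have
$$E(h_a-h_b)^2\ge\int_0^T\big(q_\tau(a,a)+q_\tau(b,b)-2p_\tau(a,b)\big)d\tau\ge2g\log\min(R,|a-b|)-C .$$
Finally, $|a-b|\le2C'R$. ∎

### 5.3. Verification of (H2)

Let $Q$ be a square of side $\rho$ that meets $D$. Put
$$R=\tfrac12\max_{3Q\cap D}r,\qquad k=\log(R/\rho),\qquad\delta=\sqrt g/4 .$$
It suffices to prove that $P(M_Q>t_*)\le Ce^{-ck}$ when $k$ exceeds a large universal constant. In that case $R$ is unscreened. Write $h=\psi+\varphi$ with $\psi=h^{5Q}$, and fix $x_0\in Q$.

*The coarse field.* By (3) and (H1), $\operatorname{Var}\varphi_x\le Ck$ on $3Q$. On $D\cap5Q$ we have $(4+\kappa(x))\varphi_x=\sum_{y\sim x}\varphi_y$, and $\varphi$ vanishes off $D$. So $|\varphi|$ is subharmonic for simple random walk throughout $5Q$.

Let $\bar\varphi$ be the harmonic extension of $|\varphi|$ from the inner boundary of $3Q$. By Harnack's inequality, $\max_Q|\varphi|\le C\bar\varphi(x_0)$. Hence $E\max_Q|\varphi|\le C\sqrt k$, and Borell–TIS gives
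$$P\big(\max_Q\varphi>\delta k\big)\le Ce^{-ck}.\tag{17}$$

*The fine field.* Put $s=t_*-\delta k-1$ and $\mu=E(\max_{Q\cap D}\psi-s)_+$. Take $S$ from Lemma 8, and let $K$ be a large universal integer. For $z\in\mathbb Z^2$ put
$$Q_z=\{x\in Q\cap D:\ z+K(x-x_0)\in S\},\qquad\mu_z=E\big(\max_{Q_z}\psi-s\big)_+ .$$
The maximizer of $\psi$ on $Q\cap D$ lies in exactly $|S|$ of the sets $Q_z$. Hence $\sum_z\mu_z\ge|S|\mu$. Let $d=\lceil\sqrt{R\rho}\,\rceil$. Some coset $\mathcal Z$ of $d\mathbb Z^2$ then satisfies
$$\sum_{z\in\mathcal Z}\mu_z\ge|S|\mu/d^2\ge ce^k\mu.\tag{18}$$

Let $\theta^2=gk/4$, and let $\psi^z$ be independent copies of $\psi$. For $z\in\mathcal Z$ and $x\in Q_z$, compare
$$X(z,x)=\theta\zeta_z+\psi^z_x\qquad\text{with}\qquad Y(z,x)=h_{z+K(x-x_0)} .$$
We check the hypotheses of (4) using (14), (15) and Lemma 8.

- **Same $z$, and $x\ne x'$.** The squared increment of $X$ has mean at most $2g\log|x-x'|+C$. For $Y$ the mean is at least $2g\log(K|x-x'|)-C$.
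- **Different $z$.** For $X$ the mean is at most $2g(\log\rho+k/4)+C$. For large $k$ the image points are at distance at least $d-K\rho\ge d/2$. So for $Y$ it is at least $2g(\log\rho+k/2)-C$.
- **Variances.** We have $EX^2\le g(\log\rho+k/4)+C$ and $EY^2\ge g(\log\rho+k)-C$.

Choose first $K$ and then the lower bound on $k$ large enough. Then (4) gives $E(\max X-t_*)_+\le1$. Lemma 6 and (18) yield $\mu\le Ce^{-k/2}$.

Since $P(\max_{Q\cap D}\psi>t_*-\delta k)\le\mu$, this and (17) prove (H2). Theorem 1 follows from Proposition 5. ∎

## 6. Proof of Theorem 2

Put $V=[0,N)^2\cap\mathbb Z^2$ and $\ell=\lceil e^{\sqrt{\log N}}\rceil$. Thus $\ell=N^{o(1)}$, and $\ell$ eventually exceeds every power of $\log N$.

In this section $h^A$ is the GFF on $\mathcal C\cap A$, $G_A$ is its covariance, $h=h^V$, and $g=1/(2\pi\bar a)$. All constants are deterministic. Statements about the environment hold $\mathbf P$-almost surely for all large $N$.

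### 6.1. Inputs

**(P1)** Dario and Gu [10, Theorem 2] show that the potential kernel $\mathfrak a$ of $\mathcal C$ satisfies
$$\big|\mathfrak a(x,y)-g\log\|x-y\|_2-\mathcal K(y)\big|\le C|x-y|^{-1/2}\quad\text{for }|x-y|\ge\mathcal M(y).$$
Here $\mathcal K(y)$ does not depend on $x$, and $\mathcal M(y)$ has a stretched exponential tail, uniformly in $y$. By Borel–Cantelli, $\mathcal M\le\ell$ on $\mathcal C\cap3V$.

**(P2)** Abe [1, Theorem 1.1 and Remark 2.2] shows that, almost surely for large $n$, the largest cluster of $[-n,n]^2$ has resistance diameter at most $C\log n$. This cluster contains every open path in the box of diameter greater than $C\log n$. (The case $p=1$ is classical.) Taking $n=4N$ and using Rayleigh monotonicity, we get
$$G_A(x,x)\le C_*\log N\qquad(A\subset3V).$$

**(P3)** Every finite cluster meeting $3V$ has diameter at most $C\log N$, and $\mathcal C$ meets $\frac18V$. These are standard facts [15].

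We have $G_A(x,y)=E_x\mathfrak a(X_{\tau_A},y)-\mathfrak a(x,y)$, and $\mathcal K(y)$ cancels in this difference. Let $(A,A')$ be either $(3V,2V)$ or $(V,\frac12V)$. For $x,y,y'\in\mathcal C\cap A'$ with $|x-y|,|x-y'|\ge\ell$, (P1) gives
$$G_A(x,y)=g\log\frac N{|x-y|}+O(1),\qquad|G_A(x,y)-G_A(x,y')|\le C\Big(\frac{|y-y'|}\ell+\ell^{-1/2}\Big).\tag{19}$$
Since $G_V\le G_{3V}$, (19) and (P2) prove (H1) with $r\equiv N$.

### 6.2. Cells

A *cell* is a square $B$ of side $\ell$. Let $d(B,B')$ be the distance between the lower left corners of two cells. Take cells at mutual distance at least $4\ell$, with every $5B\subset A'$. The Markov property gives an independent decomposition
$$h^A=\varphi+\sum_Bh^{3B}.$$
By (3) and (19), for $x\in\mathcal C\cap B$ and $y\in\mathcal C\cap B'$,
$$\operatorname{Cov}(\varphi_x,\varphi_y)=g\log\frac N{\max(\ell,d(B,B'))}+O(1),\tag{20}$$
$$E(\varphi_x-\varphi_y)^2\le C(|x-y|/\ell)^{1/2}\quad\text{if }B=B'.\tag{21}$$

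By (P3), $\mathcal C\cap\frac14V$ contains at least $c\sqrt N$ points at mutual distance at least $\sqrt N$. By (20) and Sudakov's inequality, $EM_N\ge c\log N$. We have $t_*\ge EM_N-1$, and (P2) with a union bound gives an upper bound on $t_*$. So for some $\beta>0$,
$$3\beta\log N\le t_*\le C\log N.\tag{22}$$

Let $I_n=\{0,\dots,n-1\}^2$. Define a reference field $\Phi$ on $I_n$ as follows. Take $\sqrt{2\pi g}$ times the unit-conductance GFF on $3I_n$, and add i.i.d. centred normals of variance $A_0$. The large constant $A_0$ is fixed in Lemma 10. With errors independent of $A_0$,
$$E\Phi_i^2=g\log n+A_0+O(1),\qquad E(\Phi_i-\Phi_j)^2=2g\log|i-j|+2A_0+O(1)\quad(i\ne j).\tag{23}$$

An *$n$-array* with integer spacing $d\ge4\ell$ is a family of cells $\mathcal B=(B_i)_{i\in I_n}$ with $B_i=B_0+di$ and $5B_i\subset2V$. Put
$$Y_B=\max_{\mathcal C\cap B}h^{3B},\qquad W_{\mathcal B}=\max_i(\Phi_i+Y_{B_i}),\qquad f_{\mathcal B}(s)=E(W_{\mathcal B}-s)_+,$$
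where $\Phi$ and the $Y_{B_i}$ are independent. The next lemma replaces translation invariance.

**Lemma 9.** There are $\varepsilon>0$ and deterministic nonincreasing functions $F_{N,n}$, tending to $0$ at $+\infty$, such that
$$|f_{\mathcal B}(s)-F_{N,n}(s)|\le\tfrac12F_{N,n}(s)+N^{-\varepsilon}$$
for all $n$, all $n$-arrays $\mathcal B$, and all integers $s\in[\beta\log N,N]$.

**Proof.** We first make $Y_B$ local. Take the GFF on those vertices of $3B$ that are joined to $(3B)^c$ by an open path. Let $\tilde Y_B$ be its maximum over such vertices that lie in $B$ and have variance at most $C_*\log N$.

The law of $\tilde Y_B$ depends only on the edges that meet $3B$. By (P2) and (P3), it equals the law of $Y_B$ for all cells under consideration.

Let $X_i=(\Phi_i+\tilde Y_{B_i}-s)_+$ and $f=E\max_iX_i$. Then $f$ is a function of $n^2$ i.i.d. local environments. So $F_{N,n}(s):=\mathbf Ef$ does not depend on the position or spacing of the array.

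Let $f_i=E\max_{j\ne i}X_j$, with $f_i=0$ if $n=1$. This does not depend on the $i$th local environment. For some $\varepsilon>0$, in every environment,
$$0\le f-f_i\le EX_i\le\ell^2E\big(\sqrt{C\log N}\,\zeta-\beta\log N\big)_+\le N^{-2\varepsilon}.$$
Also $\sum_i(f-f_i)\le f$, because at most one index can lower the maximum when it is removed.

These conditions say that $Z=N^{2\varepsilon}f$ is self-bounding. The inequality of Boucheron, Lugosi and Massart [6, Theorem 6.12] gives
$$\mathbf P(|Z-\mathbf EZ|\ge u)\le2\exp\Big(-\frac{u^2}{2\mathbf EZ+2u/3}\Big).$$
For $u=\frac12\mathbf EZ+N^\varepsilon$, this is at most $2e^{-N^\varepsilon/5}$. There are only polynomially many pairs $(\mathcal B,s)$, so Borel–Cantelli completes the proof. ∎

### 6.3. Two comparisons

For an integer $\rho\ge\ell$ put
$$n=\lceil\rho/(4\ell)\rceil,\qquad k=\log(N/\rho).$$
Then $\log(N/\ell)=k+\log n+O(1)$.

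**Lemma 10.** The constants $A_0$ and $k_0$ can be chosen so that the following hold whenever $k\ge k_0$.

(a) For every square $Q$ of side $\rho$ meeting $V$, there are sixteen $n$-arrays such that, for all $s$,
$$E(M_Q-s)_+\le\sum_{\mathcal B}E\big(\sqrt{gk}\,\zeta+W_{\mathcal B}+C-s\big)_+ .$$

(b) There are at least $ce^k$ $n$-arrays $\mathcal B_j$ such that, with $\theta^2=gk/4$ and independent $W_{\mathcal B_j}$,
$$E\big(\max_j(\theta\zeta_j+W_{\mathcal B_j})-t_*\big)_+\le1 .$$

**Proof.** (a) By the Markov property and Jensen's inequality, we may replace $h^V$ by $h^{3V}$. Cover $Q$ by sixteen $n$-arrays of spacing $4\ell$. Consider one of them, ignore the cells that miss $\mathcal C$, and write $h^{3V}=\varphi+\sum_ih^{3B_i}$.

Choose $x_i\in\mathcal C\cap B_i$. Let the fields $\chi_i$ be independent, with $\chi_i$ distributed as $(\varphi_x-\varphi_{x_i})_{x\in\mathcal C\cap B_i}$. Let $\Phi'$ be the reference field with $A_0/2$ in place of $A_0$. With all terms independent, put
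$$\tilde\varphi_x=\sqrt{gk}\,\zeta+\Phi'_i+\chi_i(x)\qquad(x\in\mathcal C\cap B_i).$$

Within a cell, $\tilde\varphi$ and $\varphi$ have increments with the same law. If $A_0$ is large, (20) and (23) show that $\tilde\varphi$ has larger variances, and larger mean squared increments between cells. By (4) we may replace $\varphi$ by $\tilde\varphi$. The maximum over the array is then at most
$$\sqrt{gk}\,\zeta+\max_i\big(\Phi'_i+\max\chi_i+Y_{B_i}\big).$$

By (21) and Dudley's inequality, $E\max\chi_i\le C$. Also $\max\chi_i$ is a $C$-Lipschitz function of a standard Gaussian vector. Apply the Maurey–Pisier inequality for one index at a time. If $A_0$ is large, replacing each $\max\chi_i$ by $C+\sqrt{A_0/2}\,\zeta_i$ can only increase the expected positive part. This turns $\Phi'$ into $\Phi$ and proves (a).

(b) Let $K$ be a large integer. An $n$-array of spacing $K\ell$ has diameter at most $2K\rho$. For large $k$ we can therefore place at least $cN/\rho=ce^k$ such arrays in $\frac14V$, at mutual distance at least $\sqrt{N\rho}$.

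Decompose $h^V$ using all their cells. Compare $\varphi$ with the field equal to $\theta\zeta_j+\Phi^{(j)}_i$ on cell $i$ of array $j$, where the $\Phi^{(j)}$ are independent copies of $\Phi$. Within a cell this field is constant. In the remaining cases, (20) and (23) give these bounds on second moments.

| Quantity | Comparison field, at most | $\varphi$, at least |
|---|---|---|
| Increment between cells $i\ne i'$ of one array | $2g\log\lvert i-i'\rvert+C$ | $2g\log(K\lvert i-i'\rvert)-C$ |
| Increment between arrays | $2g(\log n+k/4)+C$ | $2g(\log n+k/2)-C$ |
| Value at a point | $g(\log n+k/4)+C$ | $g(\log n+k)-C$ |

Choose $K$ and then $k_0$ large. Add the independent fields $h^{3B}$ to both sides and apply (4). ∎

### 6.4. Verification of (H2)

Let $\rho\ge\ell$ and $k\ge k_0$. Put $\delta=\min(\beta,\sqrt g/4)$ and $s=\lfloor t_*-\delta k\rfloor$. By (22), $s$ lies in the range of Lemma 9.

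By Lemma 10(b) and Lemma 6, some $n$-array has $f_{\mathcal B}(s)\le Ce^{-k/2}$. Since $k\le\log N$, Lemma 9 gives
$$F_{N,n}(s)\le Ce^{-ck}.\tag{24}$$
Using Lemma 9 again, $f_{\mathcal B}(s)\le Ce^{-ck}$ for every $n$-array. Now Lemma 10(a) yields
$$P(M_Q>t_*)\le E(M_Q-t_*+1)_+\le\sum_{\mathcal B}\Big[f_{\mathcal B}(s)+E\big(\sqrt{gk}\,\zeta+C-\delta k\big)_+\Big]\le Ce^{-ck}.$$

For $k<k_0$ this bound is trivial. A square of side $\rho<\ell$ lies in a square of side $\ell$, and $\log(N/\ell)\ge\frac12\log(N/\rho)$. So (H2) holds for all squares. Proposition 5 gives (1) and $|EM_N-t_*|\le C$.

### 6.5. Deterministic centring

Take $\rho=\lfloor e^{-k_1}N\rfloor$ and the corresponding $n$. Here $k_1\ge k_0$ is a constant so large that the right side of (24) is at most $1$. Define
$$a_N=\min\{s\in\mathbb Z_{\ge0}:\ F_{N,n}(s)\le1\}.$$
By (24), $a_N\le t_*$.

Cover $V$ by a bounded number of squares of side $\rho$. For integers $s\in[\beta\log N,N]$, Lemmas 9 and 10(a) give
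$$t_*-s-C\le E(M_N-s)_+\le C\big(F_{N,n}(s)+1\big).$$
So $F_{N,n}(\lfloor t_*-C'\rfloor)>1$ for a large constant $C'$, and hence $a_N\ge t_*-C'$. This completes the proof of Theorem 2. ∎

## 7. Proof of Proposition 3

Let $p=0.99$ and $\nu=-\log(p(1-p)^2)<9.221$. We use dangling paths, as Abe [1] does. The condition $g\nu<2$ established below is the one suggested by the discussion of assumption (B.1) in [19].

*Step 1: $g\nu<2$.* Let $\tau_1,\tau_2$ be the unit shifts of the environment. The homogenized conductivity is given by the standard variational formula (see [16])
$$\bar a=\inf_{f\in L^2(\mathbf P)}\mathbf E\sum_{i=1}^2\omega_{0,e_i}\big(\mathbf 1_{i=1}+f\circ\tau_i-f\big)^2 .$$

Join two faces of $\mathbb Z^2$ when the edge between them is closed. For a face $y$, let $u(y)$ be the average second coordinate over its cluster, which is finite. Then $w(y)=u(y)-y_2$ is stationary, and $|w(y)|$ is at most the radius of that cluster about $y$. Counting self-avoiding paths gives
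$$\mathbf Ew^2\le\sum_{j\ge1}(2j-1)\,4\cdot3^{j-1}(0.01)^j<0.0438 .$$

On each oriented edge, let $J$ be the value of $u$ on the left minus its value on the right. This flow is stationary and divergence-free, and it vanishes on closed edges. Writing $J_i=J(0,e_i)$, we have, for every $f\in L^2(\mathbf P)$,
$$\mathbf E\sum_iJ_i\big(\mathbf 1_{i=1}+f\circ\tau_i-f\big)=\mathbf EJ_1=1.$$
Moreover $\mathbf E(J_1^2+J_2^2)\le1+8\mathbf Ew^2<1.351$. By Cauchy–Schwarz, $1/\bar a<1.351$. Hence
$$g\nu<\frac{1.351\cdot9.221}{2\pi}<2 .$$

*Step 2: dangling paths.* By Step 1 we can choose a small $\alpha>0$ and $b\in(\alpha\nu/2,1)$ such that
$$(g+\alpha)(1-b)>g .$$
Let $m=\lfloor\alpha\log N\rfloor$. Call a cell $B$ with central vertex $x$ *marked* if:

- the path $x,x+e_1,\dots,x+me_1$ is open;
- all other edges at $x+e_1,\dots,x+me_1$ are closed;
- $x$ is joined to the boundary of $B$ by an open path in $B\cap\{y:y_1\le x_1\}$.

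The half-plane percolates at $p=0.99$, so a cell is marked with probability at least $cN^{-\alpha\nu}$. Disjoint cells are marked independently. By (P3), the tip $x+me_1$ of a marked cell in $V$ belongs to $\mathcal C$. The variance of $h^{3B}$ at the tip is at least $m$.

Let $L=\lfloor N^b\rfloor$. In $\frac14V$, place squares of side $L$ with spacing $3L$, indexed by $I_n$ with $n\asymp N^{1-b}$. Each contains $N^{2b-o(1)}$ disjoint cells. Since $2b>\alpha\nu$, Borel–Cantelli shows that for large $N$ each square contains a marked cell.

Choose one tip $x_i$ in each square. By (20), for $i\ne j$,
$$E(h_{x_i}-h_{x_j})^2\ge2g\log\frac{L|i-j|}\ell+2m-C=2g\log|i-j|+2(gb+\alpha-o(1))\log N .$$
Fix $0<g'<(g+\alpha)/(1-b)$. We have $\log|i-j|\le(1-b)\log N+O(1)$. So by (15), for large $N$, these increments dominate those of $\sqrt{2\pi g'}$ times the unit-conductance GFF on $I_n$.

The Sudakov–Fernique inequality and [4] give $EM_N\ge(2\sqrt{g'}-o(1))\log n$. Letting $g'$ increase and using Theorem 2, we conclude that
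$$\liminf_{N\to\infty}\frac{a_N}{\log N}\ge2\sqrt{(g+\alpha)(1-b)}>2\sqrt g=\sqrt{\frac2{\pi\bar a}}.\qquad\blacksquare$$
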